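\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fz}{\mathfrak z}

\begin{document}
\title{Period Domains and Period Maps that Admit Polyhedral Fans}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}\textbf{Abstract}\end{center}
{\footnotesize
A complete fan in the sense of Kato and Usui extends all period maps of a given type at once. Watanabe and Deng found period domains of weights two and three that have no such fan.

We determine exactly which period domains have one, for all weights, Hodge numbers and polarizations. We also give a necessary and sufficient condition for a single period map to extend by a fan compatible with an arithmetic group. Finally, for Hodge numbers $(a,b,a)$ with $a\geq2$ and $b\geq11$, we show that no weak fan compatible with an arithmetic group has as its support the union of the cones of nilpotent orbits.
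\tableofcontents}

\section{Introduction}

An arithmetic quotient of a Hermitian symmetric domain has toroidal compactifications, which are indexed by polyhedral fans \cite{AMRT10}. For a general period domain $D$, Kato and Usui \cite{KU09} attach to a fan $\Sigma$ of nilpotent cones a space $\Gamma\backslash D_\Sigma$ whose boundary points are nilpotent orbits. They conjectured that there is always a \emph{complete} fan, one that accounts for every nilpotent orbit.

Watanabe \cite{Wat08} gave a counterexample of type $(2,2,2)$. Deng \cite{Den21} extended it to the types $(a,b,a)$ with $b\geq a\geq2$ and $(1,m,m,1)$ with $m\geq2$. Kato, Nakayama and Usui \cite{KNU13} replaced fans by weak fans and proposed a modified conjecture.

Later work has concentrated on one period map at a time. Calabi-Yau families are treated in \cite{Den21,Che23,Den23}, and Deng and Robles \cite{DR23} constructed weak fans for all two-parameter period maps. In any dimension, Deng and Tsimerman \cite{DT25} complete the Stein factorization of a period map without a global fan, and Liu and Shen \cite{LS26} show that this can be done projectively. These results do not decide when a fan, or a complete fan, exists.

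\medskip
We answer both questions, the first for arithmetic groups. Sections \ref{S2} and \ref{S3} contain the background. Call $D$ \emph{essentially classical} if it has K3 type $(1,b,1)$, or if its weight is odd and no two adjacent Hodge numbers, except possibly the middle pair, are both nonzero. In Section \ref{S4} we prove the following (\textbf{Theorems \ref{main}} and \textbf{\ref{nogaps}}).

\medskip\noindent\textbf{Main Result 1:} \textit{A period domain has a complete fan if and only if it is essentially classical or all its nilpotent orbits have dimension at most one. The same holds for weak fans, and the fan can be chosen strongly compatible with $G_\Z$. If no Hodge number vanishes, the domains of positive weight with a complete fan are those of type}
\[(g,g),\quad(1,b,1),\quad(a,1,a),\quad(a,1,1,a),\quad(a,1,1,1,a),\]
\textit{and those of type $(1,2,1,2,1)$ or $(1,1,1,1,1,1,1)$ whose polarization has Witt index $2$ over $\Q$.}

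\medskip
\textbf{Proposition \ref{ranktwo}} makes the criterion explicit for arbitrary Hodge numbers. In Section \ref{S5} we turn to a single period map. Call a cone \emph{classical} if it is a cone of degenerations for the Siegel or type IV domain of the same bilinear form, up to sign (Definition \ref{classical}). \textbf{Theorem \ref{maps}} gives:

\medskip\noindent\textbf{Main Result 2:} \textit{Let $\Gamma\leq G_\Z$ be neat and of finite index. A period map into $\Gamma\backslash D$ extends to $\Gamma\backslash D_\Sigma$ for some fan $\Sigma$, after a logarithmic modification, if and only if all its local monodromy cones of dimension at least two are classical.}

\medskip
The Hosono-Takagi family fails this condition. Hence the second main result of \cite{Den21} (Theorem 5.3 of the version of October 2021) does not hold as stated for fans; weak fans, as in \cite{DR23}, are needed. The Appendix confirms this with explicit matrices.

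The modified conjecture relaxes completeness to a condition on the cones alone. In Section \ref{S6} we prove \textbf{Theorem \ref{support}}:

\medskip\noindent\textbf{Main Result 3:} \textit{In type $(a,b,a)$ with $a\geq2$ and $b\geq11$, no weak fan compatible with a finite-index subgroup of $G_\Z$ has support equal to the union of the rational cones of nilpotent orbits.}

\medskip
The idea of deforming the limit filtration by the centralizer of one interior element of a cone comes from \cite{Wat08} and \cite[Lemma 4.4]{Den21}. That a cone can meet its translates in infinitely many rays is the motivation for weak fans in \cite[\S7]{KNU13}, where examples without compatible fans are given. Siegel fans are used in odd weight in \cite{Hay13,Den23}. Lemma \ref{centre} is a variant of the description of centres of centralizers in \cite{Yak09}, and our strings are a way of writing the Hodge diamonds of \cite{KPR19}.

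\section{Preliminaries}\label{S2}

Fix a lattice $H_\Z$ with a non-degenerate $(-1)^n$-symmetric form $Q$. Put $H=H_\Q$, $G=Aut(H,Q)$ and $\g=Lie(G)$. Let $D\neq\emptyset$ be a period domain of weight $n$ for $(H,Q)$, with compact dual $\check D$. Our sign convention is $i^{p-q}Q(x,\bar x)>0$ on $H^{p,q}$.

A vector of type $(p,q)$ has \textbf{level} $(p-q)/2$. We write $h_j$ for the Hodge number of level $j$ and regard $h$ as a function on $\frac n2+\Z$. Levels are unaffected by Tate twists, which we suppress.

For even $n$ we put $(x,y)=-Q(x,y)$ and write $w$ for the Witt index of $Q$ over $\Q$. A rational quadratic space carries a polarized Hodge structure with Hodge numbers $h$ exactly when $(\,,)$ has signature $(\sum_{j\text{ odd}}h_j,\sum_{j\text{ even}}h_j)$. We identify $\Lambda^2H$ with $\g$ by $(x\wedge y)z=(z,x)y-(z,y)x$. The hyperbolic plane is denoted by $U$.

\begin{definition}
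A \textbf{cone} $\sigma\subset\g_\R$ is a sharp convex cone generated by finitely many commuting nilpotent elements $N_j\in\g_\Q$. Its relative interior is $\sigma^\circ$ and its span is $\sigma_\R$. For $F\in\check D$, the pair $(\sigma,F)$ is a \textbf{nilpotent orbit} if $\sigma\subset F^{-1}\g$ and $\exp(\sum z_jN_j)F\in D$ whenever all $\mathrm{Im}\,z_j\gg0$. If such an $F$ exists, $\sigma$ is \textbf{polarizable}.
\end{definition}

Faces of polarizable cones are polarizable. Let $W(N)$ be the weight filtration of $N$, centred at $0$.

\begin{theorem}[\cite{Sch73,CK82,CKS86}]\label{cks}
The pair $(\sigma,F)$ is a nilpotent orbit if and only if $\sigma\subset F^{-1}\g$, the filtration $W=W(N)$ is the same for all $N\in\sigma^\circ$, and $(W[-n],F)$ is a mixed Hodge structure polarized by every $N\in\sigma^\circ$.
\end{theorem}

Given the first two conditions, it suffices to check the third for one $N$. Indeed, the Hermitian forms in question are non-degenerate and vary continuously over $\sigma^\circ$. The real elements of $F^{-1}\g\cap W_{-2}\g$ are morphisms of type $(-1,-1)$, and
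\begin{equation}\label{vanish}
\g_\R\cap F^{-1}\g\cap W_{-3}\g=0.
\end{equation}

Let $N\in\sigma^\circ$ be rational, and complete it to a rational $\mathfrak{sl}_2$-triple. This grades $H$ and $\g$, with $N$ in degree $-2$, and gives an orthogonal decomposition
\[H=\bigoplus_{k\geq0}H_{(k)},\qquad H_{(k)}=P_k\otimes S_k,\]
where $S_k$ is irreducible of dimension $k+1$. We identify $P_k$ with the degree $k$ part of $H_{(k)}$ and with the primitive part of $Gr^W_k$. It carries a Hodge structure polarized by $Q_k(x,y)=Q(x,N^ky)$. The centralizer of $N$ is
\[\fz(N)=\fu(N)\oplus\bigoplus_k\mathfrak{aut}(P_k,Q_k),\]
where $\fu(N)$ is the part of negative degree. For $X\in\sigma_\R$, the degree $-2$ component $\bar X$ is a morphism of the graded Hodge structures. By \eqref{vanish}, $X\mapsto\bar X$ is injective.

Choose a basis of each $P_{k,\C}$ consisting of vectors of pure type. A basis vector of level $c$ gives the \textbf{string} $\{c-\frac k2,\dots,c+\frac k2\}$, of length $k+1$ and centre $c$. The function $h$ is the sum of the indicator functions of the strings. Strings with nonzero centre occur in mirror pairs.

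\begin{definition}
Let $\delta_j$ be the indicator function of $j$. The \textbf{blocks} are
\[B_i=\delta_{i+\frac12}+\delta_{i-\frac12}+\delta_{-i+\frac12}+\delta_{-i-\frac12}\qquad(0<i\in\tfrac{n+1}2+\Z),\]
together with $B_0=\delta_{1/2}+\delta_{-1/2}$ for odd $n$, and $B_0=\delta_1+\delta_0+\delta_{-1}$ for even $n$.

We say $D$ is \textbf{essentially classical} if $n$ is odd and $h\geq B_i$ for no $i>0$, or if $h=\delta_1+b\delta_0+\delta_{-1}$ for some $b$ (\textbf{K3 type}).
\end{definition}

A string of length at least two and centre $0$ dominates $B_0$. A mirror pair of strings of length at least two dominates some $B_i$ with $i>0$. For odd $n$, a string of centre $0$ and length at least four dominates $B_1$.

\section{Fans and Kato-Usui Spaces}\label{S3}

\begin{definition}
Let $\Sigma$ be a nonempty set of cones closed under taking faces, with support $|\Sigma|$. It is a \textbf{fan} if distinct members have disjoint interiors. It is a \textbf{weak fan} if $\sigma=\tau$ whenever $\sigma,\tau\in\Sigma$ have a common interior point and both $(\sigma,F)$ and $(\tau,F)$ are nilpotent orbits for some $F$. It is \textbf{compatible} with $\Gamma\leq G_\Z$ if it is stable under $Ad(\Gamma)$.
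\end{definition}

If $\Gamma$ has finite index, every rational nilpotent $N$ has a positive multiple in $\log\Gamma$. So compatibility then implies the strong compatibility of \cite{KU09}.

Let $A\subset\g_\Q$ be a subspace of commuting nilpotent elements. Let $V\subset A^*$ be a submonoid with $V\cap-V=0$ and $V\cup-V=A^*$. Write $\mathcal F(A,V)$ for the set of cones $\sigma$ spanning $A_\R$ such that every $\lambda\in A^*$ that is nonnegative on $\sigma$ lies in $V$.

\begin{definition}\label{complete}
A weak fan $\Sigma$ is \textbf{complete} if, for every $(A,V)$ and every nilpotent orbit $(\sigma,F)$ with $\sigma\in\mathcal F(A,V)$, there is $\tau\in\Sigma$ such that $\tau\cap A_\R\in\mathcal F(A,V)$, the interior $\tau^\circ$ meets $A_\R$, and $(\tau,F)$ is a nilpotent orbit.
\end{definition}

In a fan, the first two conditions single out the minimal $\tau$ with $\tau\cap A_\R\in\mathcal F(A,V)$. Thus this is the condition $D_{val}=D_{\Sigma,val}$ of \cite[12.6.1]{KU09} and \cite[\S4]{Den21}.

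\begin{lemma}\label{val}
\begin{description}
\item[(i).] If $\Sigma$ is complete and $(\sigma,F)$ is a nilpotent orbit, there is a nilpotent orbit $(\tau,F)$ with $\tau\in\Sigma$, $\sigma_\R\subset\tau_\R$ and $\sigma^\circ\cap\tau^\circ\neq\emptyset$.
\item[(ii).] If $\sigma\in\mathcal F(A,V)$ is a finite union of cones $\sigma_j$, then some $\sigma_j$ lies in $\mathcal F(A,V)$.
\end{description}
\end{lemma}

\begin{proof}
A nonempty sum of nonzero elements of $V$ is nonzero. By Gordan's theorem, finitely many nonzero elements of $V$ are therefore simultaneously positive at some point of $A$.

For (i), let $A$ be the rational span of $\sigma$, and define $V$ by the lexicographic order for a basis of $A$ contained in $\sigma$. Take $\tau$ from Definition \ref{complete}. The facet equations of $\sigma$ and of $\tau\cap A_\R$ lie in $V$, so these two cones share an interior point. It lies in $\tau^\circ$ because $A_\R$ meets $\tau^\circ$.

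If (ii) fails, there are $\lambda_j\notin V$ with $\lambda_j\geq0$ on $\sigma_j$. A point at which the facet equations of $\sigma$ and all the $-\lambda_j$ are positive lies in $\sigma$ but in no $\sigma_j$.
\end{proof}

\begin{definition}\label{classical}
Define a collection $\mathcal C$ of subsets of $\g_\R$ as follows.
\begin{description}
\item[(i).] For odd $n$, it consists of the sets $\pm C(I)$, where $I\neq0$ is a rational isotropic subspace and
\[C(I)=\{N\in\g_\R\mid \mathrm{Im}\,N=I_\R,\ Q(x,Nx)\geq0\text{ for all }x\in H_\R\}.\]
\item[(ii).] For even $n$ and $(\,,)$ of signature $(2,s)$, it consists of the components of $\{e\wedge v\mid v\in e^\perp_\R,\ (v,v)>0\}$ for rational isotropic $e\neq0$, and of the rays $\R_{>0}\,e\wedge f$ with $e,f$ a basis of a rational isotropic plane.
\item[(iii).] Otherwise it is empty.
\end{description}
A cone is \textbf{classical} if its interior lies in a member of $\mathcal C$.
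\end{definition}

The members of $\mathcal C$ are the self-adjoint cones of the rational boundary components of the Siegel or type IV domain of $G$ and of its complex conjugate.

\begin{theorem}[{\cite[Chap. II--III]{AMRT10}}]\label{amrt}
There is a $G_\Z$-compatible fan $\Sigma_0$ such that every nonzero member is classical, and every classical cone is covered by finitely many members.
\end{theorem}

To obtain this form of the statement, take a toroidal fan for a finite-index subgroup together with its negative, and pass to the common refinement of the finitely many $G_\Z$-translates.

\section{The Complete Fan Conjecture}\label{S4}

Our obstructions for Main Results 1 and 2 both rest on the following lemma.

\begin{lemma}\label{centre}
Let $N\neq0$ be a rational nilpotent element. Suppose $X\in\fz(N)_\R$ has degree $-2$, commutes with $\fu(N)$, and is not a multiple of $N$. Then either
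\begin{description}
\item[(A).] $N^2=0$, or
\item[(B).] $n$ is even, $H=H_{(2)}\oplus H_{(0)}$ and $\dim P_2=1$.
\end{description}
\end{lemma}

\begin{proof}
Work over $\R$, and write $*$ for the $Q$-adjoint. If $\varphi\in End(H)$ has negative degree and commutes with $N$, then $\varphi-\varphi^*\in\fu(N)$. Let $\pi_k$ be the projection to $H_{(k)}$ and put $X_{lk}=\pi_lX\pi_k$, so that $X_{lk}^*=-X_{kl}$.

Since $N\pi_k\in\fu(N)$, for $l\neq k$ we have $NX_{lk}=X_{lk}N=\pi_l[X,N\pi_k]=0$. Thus $X_{lk}$ only maps the degree $k$ part of $H_{(k)}$ to the degree $-l$ part of $H_{(l)}$. It therefore vanishes unless $\{k,l\}=\{0,2\}$.

Suppose $X_{02}\neq0$. Let $k\geq1$ with $P_k\neq0$, and let $\varphi\colon H_{(0)}\to N^kP_k$ be any linear map, extended by zero. If $k\neq2$, then
\[\pi_k[X,\varphi-\varphi^*]\pi_2=-\varphi X_{02},\]
which is nonzero for a suitable $\varphi$. Hence $H=H_{(2)}\oplus H_{(0)}$. For $k=2$ the left side equals $(\varphi X_{02})^*-\varphi X_{02}$. So the form $Q(\varphi X_{02}x,y)$ on $P_2$ is $(-1)^n$-symmetric for every $\varphi$. These forms include $\lambda(x)\mu(y)$ for a fixed $\lambda\neq0$ and every linear form $\mu$. This forces (B).

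Suppose $X_{02}=0$. Then $X=\sum_{k\geq1}A_k\otimes N$ with $A_k$ self-adjoint on $P_k$. If $k>l\geq1$ both occur, take $\varphi=f\otimes s$, where $f\colon P_k\to P_l$ is arbitrary and $s\colon S_k\to S_l$ is a surjection of degree $l-k$ commuting with $N$. We obtain $A_lf=fA_k$ for all $f$, so $A_k$ and $A_l$ are the same scalar. As $X\notin\R N$, only one $k\geq1$ occurs.

If $k\geq2$, then $0=[X,B\otimes N]=[A_k,B]\otimes N^2$ shows that $A_k$ commutes with every self-adjoint $B$. When $Q_k$ is symmetric, every line is the image of such a $B$. When $Q_k$ is alternating, every plane is, and in dimension two all self-adjoint operators are scalar. In each case $A_k$ is scalar, a contradiction. Hence $k=1$, which is (A).
\end{proof}

\begin{lemma}\label{rigid}
Let $(\sigma,F)$ be a nilpotent orbit with $\dim\sigma\geq2$, and let $N\in\sigma^\circ$ be rational.
\begin{description}
\item[(i).] Suppose $[\fz(N)_\R,\sigma]\subset F^{-1}\g$. Then either $D$ has K3 type, or $n$ is odd and the strings of length at least two are two or more copies of $\{\pm\frac12\}$.
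\item[(ii).] Suppose a finite-index subgroup of the stabilizer of $N$ in $G_\Z$ fixes $\sigma$ pointwise. Then $\sigma$ is classical.
\end{description}
\end{lemma}

\begin{proof}
In both cases $[\fu(N),\sigma]=0$. In (i) this follows from \eqref{vanish}. In (ii) it holds because, for rational $M\in\fu(N)$, the subgroup contains $\exp(kM)$ for infinitely many integers $k$. Take $X\in\sigma\setminus\R N$ and apply Lemma \ref{centre} to $\bar X$. In both (A) and (B) we have $W_{-3}\g=0$, so $X=\bar X$.

\emph{Case} (A). Here $X=A_1\otimes N$, where $A_1$ is a non-scalar self-adjoint endomorphism of the real Hodge structure $P_1$. It is symmetric for the Hodge metric. So $P_{1,\R}$ is the orthogonal sum of at least two eigenspaces $E_\lambda$, which are Hodge substructures. For a linear map $f\colon E_\lambda\to E_\mu$ with $\lambda\neq\mu$, the corresponding component of $[f-f^*,A_1]$ is $(\lambda-\mu)f$.

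Under (i), every such $f$ is therefore a morphism of Hodge structures. Hence $P_1$ is pure of level $0$, which is the second alternative.

Under (ii), note that $A_1$ does not commute with $\mathfrak{aut}(P_1)$. An indefinite symmetric polarization has rank at least three. So if $Q_1$ were alternating or indefinite, every arithmetic subgroup of $Sp(P_1)$ or $SO(P_1)$ would be Zariski dense \cite{Bor60}, contrary to the hypothesis. Thus $Q_1$ is symmetric and definite, $n$ is odd, and $N\in\pm C(W_{-1})$. Since $W$ is constant on the connected set $\sigma^\circ$, the cone $\sigma$ is classical.

\emph{Case} (B). Here $N=e\wedge v$, where $e$ spans $W_{-2}$. The formula
\begin{equation}\label{sign}
Q(x,N^2x)=(x,e)^2(v,v)
\end{equation}
gives $(v,v)>0$. Modulo $N$ we have $X=e\wedge u$, where $0\neq u\in P_{0,\R}$ has level $0$. In particular $(u,u)<0$.

Under (i), the space $\mathfrak{so}(P_0)u=u^\perp\cap P_{0,\R}$ also has level $0$, so $D$ has K3 type. Under (ii), Zariski density again shows that $P_0$ is definite. Then $(\,,)$ has signature $(2,s)$ on $H$, and $\sigma$ is classical.
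\end{proof}

\begin{theorem}\label{main}
For any period domain $D$ the following are equivalent:
\begin{description}
\item[(i).] There is a complete weak fan.
\item[(ii).] There is a complete fan strongly compatible with $G_\Z$.
\item[(iii).] $D$ is essentially classical, or every polarizable cone has dimension at most one.
\end{description}
\end{theorem}

\begin{proof}
Clearly (ii) implies (i). Assume (i), and let $\Sigma$ be a complete weak fan. Let $(\sigma,F)$ be any nilpotent orbit with $\dim\sigma\geq2$. Take $\tau$ as in Lemma \ref{val}(i), and a rational $N\in\sigma^\circ\cap\tau^\circ$.

Fix $M\in\fz(N)_\R$ and put $F_t=\exp(tM)F$ for $t\in\R$. Then $(\R_{\geq0}N,F_t)$ is a nilpotent orbit. By Lemma \ref{val}(i), there is a nilpotent orbit $(\tau_t,F_t)$ with $\tau_t\in\Sigma$ and $N\in\tau_t^\circ$. As $\Sigma$ is countable, one cone $\tau'$ equals $\tau_t$ for uncountably many $t$. The condition
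\begin{equation}\label{analytic}
Ad(\exp(-tM))\tau'\subset F^{-1}\g
\end{equation}
is analytic in $t$, so it holds for all $t$.

In particular $\tau'\subset F^{-1}\g$. The weight filtration is constant on $\tau'^\circ$, and $N\in\tau'^\circ$ polarizes $(W[-n],F)$. By Theorem \ref{cks}, $(\tau',F)$ is a nilpotent orbit, so the weak fan axiom gives $\tau'=\tau$. Differentiating \eqref{analytic} now yields $[M,\sigma]\subset F^{-1}\g$.

Thus the conclusion of Lemma \ref{rigid}(i) holds for every nilpotent orbit of dimension at least two. If one exists and $D$ is not of K3 type, then $n$ is odd and $h_{1/2}\geq2$. Suppose $h\geq B_i$ for some $i>0$. Then $h\geq B_0+B_i$. The direct sum construction in the proof of Proposition \ref{ranktwo} below gives a two-dimensional nilpotent orbit containing the string $\{i\pm\frac12\}$, a contradiction. This proves (iii).

Now assume (iii). If all polarizable cones have dimension at most one, they themselves form a complete $G_\Z$-compatible fan.

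Otherwise $D$ is essentially classical. Let $(\sigma,F)$ be a nilpotent orbit with $\sigma\neq0$. For odd $n$, the only string of length at least two that can occur is $\{\pm\frac12\}$. So $\sigma^\circ\subset C(I)$, where $I=W_{-1}$ has level $0$, and $W_{-2}\g=Sym^2I$. In K3 type there are two possibilities. Either $N=e\wedge v$ with $(v,v)>0$ and $e^\perp/e$ of level $0$, or $N=e\wedge f$ for an isotropic plane and $W_{-2}\g$ is a line. In every case $\sigma^\circ$ lies in a member $C$ of $\mathcal C$ with $C\subset F^{-1}\g$, and $W$ is constant on $C$. By Theorem \ref{cks}, $(\tau,F)$ is a nilpotent orbit whenever $\tau^\circ\subset C$.

Let $\sigma\in\mathcal F(A,V)$. By Theorem \ref{amrt} and Lemma \ref{val}(ii), some $\tau\in\Sigma_0$ has $\sigma\cap\tau\in\mathcal F(A,V)$, and hence $\tau\cap A_\R\in\mathcal F(A,V)$. If $\tau$ is minimal with the former property, then $\tau^\circ$ meets $\sigma^\circ$, so $\tau^\circ\subset C$. Hence $\Sigma_0$ is complete.
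\end{proof}

It remains to decide when a polarizable cone of dimension two exists. Because cones are rational, the answer in even weight depends on $Q$.

\begin{prop}\label{ranktwo}
For odd $n$, a polarizable cone of dimension at least two exists if and only if $h\geq B_i+B_j$ for some $i,j\geq0$. For even $n$, one exists if and only if one of the following holds:
\begin{description}
\item[(a).] $h_0\geq2$, $h_1\geq1$ and $w\geq1$;
\item[(b).] $h\geq B_i+B_{i+1}$ for some $i>0$, $w\geq2$, and either $\dim H>8$ or $\det Q$ is a square;
\item[(c).] $h\geq B_0+B_i$ for some $i>0$, and $w\geq3$;
\item[(d).] $h\geq B_i+B_j$ for some $i,j>0$, and $w\geq4$.
\end{description}
In both cases $i=j$ is allowed.
\end{prop}

\begin{proof}
\emph{Existence.} It suffices to build the orbit on a non-degenerate rational subspace, with Hodge numbers at most $h$. The orthogonal complement then has the dimension and signature needed to carry a constant Hodge structure with the remaining numbers.

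Let $E$ be the standard nilpotent orbit of weight one and rank two. For $i>0$, let $T_i$ be a polarized rational Hodge structure of rank two with levels $\pm i$. Then $E\otimes T_i$ is a one-dimensional nilpotent orbit with Hodge numbers $B_i$. For even $n$, its quadratic space is $U^2$. The block $B_0$ is realized by $E$ for odd $n$. For even $n$ it is realized by $e\wedge v$ on $U\oplus\langle v\rangle$, for any $v$ with $(v,v)>0$. The direct sum of two of these orbits is two-dimensional. This settles odd $n$, (c) and (d); in (c), the signature provides $v$ in the complement of $U^3$.

In (a), the complement of $U$ contains a rational plane $L$ of signature $(1,1)$. The type $(1,2,1)$ domain of $U\oplus L$ has two-dimensional nilpotent orbits with cones in $e\wedge L$.

In (b), write $H=U^2\oplus H'$. We claim that $H'$ contains a space of signature $(2,2)$ and square determinant. If $\dim H=8$, this is $H'$ itself. Otherwise $H'$ contains a space of signature $(3,2)$ or $(2,3)$. That space is isotropic by Meyer's theorem, so it represents its determinant, and we take the complement of a representing vector. A space as claimed has the form $T_{i+1/2}\otimes L$, for a suitable definite binary form on $T_{i+1/2}$ and a plane $L$ of signature $(1,1)$. The orbit on $T_{i+1/2}\otimes(U\oplus L)$ has Hodge numbers $B_i+B_{i+1}$.

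\emph{Necessity.} Take a nilpotent orbit $(\sigma,F)$ with $\dim\sigma\geq2$, and a rational $N\in\sigma^\circ$. The rational isotropic space $W_{-1}$ has dimension $\sum\lfloor\text{length}/2\rfloor$, summed over all strings. Suppose there are at least two strings of length at least two, counting a mirror pair as one. Then $h$ dominates a sum of two blocks, and for even $n$ we obtain (a), (c) or (d).

Otherwise $H=H_{(k)}\oplus H_{(0)}$, where $P_k$ has rank one and level $c=0$, or rank two and levels $\pm c$ with $c>0$. Its self-adjoint Hodge endomorphisms are scalar. So for rational $X\in\sigma\setminus\R N$, the component of $\bar X$ from $H_{(k)}$ to $H_{(0)}$ is nonzero. It kills $NH_{(k)}$. Hence $k=2$, and it is an injective morphism $P_2\to P_0$ of rational Hodge structures.

If $c=0$, we obtain (a). If $c>0$, then $h\geq B_{c-1/2}+B_{c+1/2}$, and $w\geq2$ when $n$ is even. If moreover $n$ is even and $\dim H=8$, then $P_2\cong P_0$ and their polarizations are proportional. So $H\cong U^2\oplus NP_2\oplus P_0$ has square determinant.
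\end{proof}

\begin{theorem}\label{nogaps}
Suppose $n\geq1$ and $h^{n,0},\dots,h^{0,n}$ are exactly the nonzero Hodge numbers. A complete fan exists if and only if $D$ is in the list of Main Result 1.
\end{theorem}

\begin{proof}
We apply Theorem \ref{main} and Proposition \ref{ranktwo}. The essentially classical types are $(g,g)$ and $(1,b,1)$. For $n=3$, two blocks fit under $h$ exactly when $h_{1/2}\geq2$. For odd $n\geq5$ we have $h\geq B_0+B_2$.

Let $n$ be even and $D$ not of K3 type. Then $H$ is indefinite of dimension at least five, so $w\geq1$, and (a) holds if $h_0\geq2$. Suppose $h_0=1$, so that $\dim H$ is odd. None of (a)--(d) holds for $(a,1,a)$ or $(a,1,1,1,a)$. In all other cases $h\geq B_0+B_{3/2}$ or $h\geq B_0+B_{5/2}$, so the signature is at least $(4,3)$. If $\dim H\geq9$, three applications of Meyer's theorem give $w\geq3$, and (c) holds. If $\dim H=7$, the type is $(1,2,1,2,1)$ or $(1,1,1,1,1,1,1)$, and $w\in\{2,3\}$. Here only (c) can hold, and it does exactly when $w=3$.
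\end{proof}

After Watanabe's example, completeness was relaxed to a condition on the cones alone \cite[\S12.7]{KU09}, and the conjecture was restated for $G_\Z$-compatible weak fans \cite[\S7.3]{KNU13}. We consider the relaxed condition in the form $|\Sigma|=\mathcal N$, where $\mathcal N\subset\g_\R$ is the union of all polarizable cones.

\begin{theorem}\label{support}
Let $D$ have type $(a,b,a)$ with $a\geq2$ and $b\geq11$, and let $\Gamma\leq G_\Z$ have finite index. No $\Gamma$-compatible weak fan has support $\mathcal N$.
\end{theorem}

\begin{proof}
See \textbf{Section \ref{S6}}.
\end{proof}

\begin{remark}
No local finiteness is assumed. The theorem also excludes every $\Gamma$-compatible weak fan whose polarizable members cover $\mathcal N$, since those members form a weak fan. It does not address coverings that need cones reaching outside $\mathcal N$, and we do not decide the relaxed condition for the other Hodge types.
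\end{remark}

\section{Fans for a single period map}\label{S5}

\begin{theorem}\label{finite}
Let $\sigma_1,\dots,\sigma_r$ be polarizable cones, and let $\Gamma\leq G_\Z$ have finite index. The following are equivalent:
\begin{description}
\item[(i).] The support of some $\Gamma$-compatible fan contains every $\sigma_i$.
\item[(ii).] In some $G_\Z$-compatible fan, every $\sigma_i$ is a finite union of members.
\item[(iii).] Every $\sigma_i$ of dimension at least two is classical.
\end{description}
\end{theorem}

\begin{proof}
Clearly (ii) implies (i). Let $\Sigma$ be as in (i), and let $\sigma=\sigma_i$ have dimension at least two. Choose a point of $\sigma^\circ$ lying in no proper rational subspace of $\sigma_\R$. It is interior to some $\tau\in\Sigma$. Then $\sigma_\R\subset\tau_\R$, and $\sigma^\circ\cap\tau^\circ$ contains a rational $N$. Since $\Sigma$ is a fan, the stabilizer of $N$ in $\Gamma$ preserves $\tau$ and permutes the primitive generators of its rays. A finite-index subgroup therefore fixes $\tau_\R$ pointwise, and Lemma \ref{rigid}(ii) gives (iii).

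Assume (iii). For $0\neq\tau\in\Sigma_0$, let $b_\tau$ be the sum of the primitive generators of its rays. The cones $\Delta=\langle b_{\tau_1},\dots,b_{\tau_k}\rangle$, for chains $\tau_1\subsetneq\dots\subsetneq\tau_k$, subdivide $\Sigma_0$. Put $d=\dim\g$. Let $\pi\colon|\Sigma_0|\to\R^d_{\geq0}$ be linear on each $\Delta$ and send $b_\tau$ to the basis vector with index $\dim\tau$. This map is $G_\Z$-invariant, and it identifies each $\Delta$ with a face of the orthant.

Each classical $\sigma_i$ is a union of finitely many cones $\sigma_i\cap\Delta$. Choose a finite rational subdivision of the orthant in which the images of all these cones are unions of members. Pulling it back to each $\Delta$ gives a $G_\Z$-compatible fan in which the classical $\sigma_i$ are finite unions of members. The remaining nonzero $\sigma_i$ are rays meeting $|\Sigma_0|$ only in $0$. Adding their $G_\Z$-orbits proves (ii).
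\end{proof}

Let $Y$ be the complement of a simple normal crossing divisor in a smooth projective variety $\bar Y$. Let $\varphi\colon Y\to\Gamma\backslash D$ be a period map, with $\Gamma\leq G_\Z$ neat and of finite index. Its local monodromy cones form finitely many $\Gamma$-orbits.

We use the following criterion \cite[Theorem B and \S4.3]{KU09}. For a $\Gamma$-compatible fan $\Sigma$, the map $\varphi$ extends to a logarithmic morphism into $\Gamma\backslash D_\Sigma$ exactly when, for each local nilpotent orbit $(\sigma,F)$, there is a nilpotent orbit $(\tau,F)$ with $\tau\in\Sigma$ and $\sigma^\circ\subset\tau^\circ$.

\begin{theorem}\label{maps}
There are a $\Gamma$-compatible fan $\Sigma$ and a logarithmic modification of $\bar Y$ over which $\varphi$ extends into $\Gamma\backslash D_\Sigma$ if and only if every local monodromy cone of dimension at least two is classical.
\end{theorem}

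\begin{proof}
A logarithmic modification subdivides the local cones. So if $\varphi$ extends, these cones satisfy Theorem \ref{finite}(i), and hence (iii).

Conversely, take $\Sigma$ as in Theorem \ref{finite}(ii). It induces finite subdivisions of the local cones. They agree along the boundary because $\Sigma$ is $\Gamma$-stable, so they define a logarithmic modification. Over a point with nilpotent orbit $(\sigma,F)$, each new local cone has its interior in some $\tau^\circ\subset\sigma^\circ$ with $\tau\in\Sigma$. By Theorem \ref{cks}, $(\tau,F')$ is a nilpotent orbit for every $F'\in\exp(\sigma_\C)F$, so the criterion applies.
\end{proof}

\begin{remark}\label{HT}
In type $(a,b,a)$ with $a\geq2$ there are no classical cones, so all local cones must have dimension at most one. In odd weight, classical cones satisfy $N^2=0$. The Hosono-Takagi family has a two-dimensional cone with $N^3\neq0$ \cite[\S5]{Den21}. This cone lies in the support of no fan compatible with a finite-index subgroup of $Sp(6,\Z)$.
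\end{remark}

\section{Proof of Theorem \ref{support}}\label{S6}

Suppose $\Sigma$ is a $\Gamma$-compatible weak fan with support $\mathcal N$. We find in $\Sigma$ cones that span Lorentzian lattices of arbitrarily large determinant. We then show that certain faces of small dimension have bounded determinant, because otherwise a translate would pass through the interior of a fixed cone. These two facts will contradict each other.

\subsection{Lorentzian cones}

Write $q(v)=(v,v)/2$. Since $\dim H\geq15$ and the signature is $(2a,b)$, the Hasse-Minkowski theorem shows that $H$ contains $U^2\oplus E_8(-1)$. Hence $H$ is spanned by an even lattice
\[U\oplus\Lambda,\qquad\Lambda=U\oplus E_8(-1)\oplus\Lambda',\]
with $\Lambda'$ of signature $(2a-2,b-10)$. Let $e\neq0$ be an isotropic vector in the first $U$. Isometries of $\Lambda_\Q$ are extended to $H$ by the identity on this plane.

Let $L\subset\Lambda$ be a primitive sublattice of signature $(1,b-1)$, and let $C$ be a component of $\{q>0\}\subset L_\R$. The type $(1,b,1)$ domain of $U\oplus L$ embeds in $D$, by putting a constant Hodge structure on the complement. So there is a single $F$ such that $(e\wedge\rho,F)$ is a nilpotent orbit for every rational polyhedral cone $\rho$ with $\rho^\circ\subset C$.

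\begin{lemma}\label{top}
Suppose $x\in C$ lies in no proper rational subspace of $L_\R$. Then there is a $b$-dimensional $\tau\subset\bar C$ with $x\in\tau^\circ$ and $e\wedge\tau\in\Sigma$.
\end{lemma}

\begin{proof}
The point $e\wedge x\in\mathcal N$ is interior to some $\tau'\in\Sigma$, and $e\wedge L\subset\tau'_\R$. As $\tau'$ is covered by countably many polarizable cones, $\tau'_\R\subset\sigma_\R$ for some nilpotent orbit $(\sigma,F)$. We may take $F\in D$.

The natural map $\sigma_\C\to Hom(H^{2,0},H^{1,1})$, written $X\mapsto\hat X$, is injective, since $\sigma_\C$ has type $(-1,-1)$ for the limit mixed Hodge structure. Commutativity gives
\begin{equation}\label{abelian}
Q(\hat X\alpha,\hat Y\beta)=Q(\hat Y\alpha,\hat X\beta)\qquad(X,Y\in\sigma_\C,\ \alpha,\beta\in H^{2,0}).
\end{equation}
The form $\ell=(\cdot,e)$ on $H^{2,0}$ is nonzero, because $H^{1,1}_\R$ is definite. For $v\in L$, transversality says that $(\alpha,e)(\beta,v)=(\alpha,v)(\beta,e)$. Hence $e\wedge v$ kills $\ker\ell$, and by dimension the image of $e\wedge L_\C$ is all of $\ell\otimes H^{1,1}$.

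Taking $\hat Y\in\ell\otimes H^{1,1}$ in \eqref{abelian} shows that every $\hat X$ kills $\ker\ell$. So $\dim\sigma=b$, and $\tau'=e\wedge\tau$ with $\tau$ spanning $L_\R$. Finally, $\tau'\subset\mathcal N$ and \eqref{sign} give $q\geq0$ on $\tau$. By convexity, $\tau\subset\bar C$.
\end{proof}

By a \textbf{cell} of $\Sigma$ we mean a face $\rho$ of such a $\tau$, of dimension at most three, with $\rho^\circ\subset C$. Its \textbf{vertices} are the primitive generators of its rays. Its lattice is $S=\rho_\R\cap\Lambda$, and its determinant is $|\det S|$.

\subsection{Lattice lemmas}

Call an isometric embedding $S\to\Lambda$ \textbf{good} if the induced map $\Lambda\to Hom(S,\Z)$ is onto. Call a rational subspace, or a cell, good if the inclusion of its lattice is.

\begin{lemma}\label{good}
\begin{description}
\item[(i).] If $S$ has signature $(1,s-1)$ with $s\leq3$, any two good embeddings of $S$ differ by an element of $O(\Lambda)$.
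\item[(ii).] There are finitely many $g_i\in SO(\Lambda_\Q)$, including the identity, such that every rational subspace of dimension at most three is made good by some $g_i$.
\end{description}
\end{lemma}

\begin{proof}
(i). An even indefinite lattice $R$ whose discriminant group has at most $\mathrm{rk}\,R-2$ generators is determined by its signature and its discriminant form $q_R$. Moreover $O(R)\to O(q_R)$ is onto \cite[Cor. 1.9.4, Thm. 1.14.2]{Nik79}.

Let $R$ be the orthogonal complement of a good embedding. Then $\Lambda/(S\oplus R)$ is the graph of an embedding $-q_S\to q_R$, so $q_R\cong-q_S\oplus q_\Lambda$. This group has at most $s+\mathrm{rk}\,\Lambda-10\leq\mathrm{rk}\,R-2$ generators, and $R$ has signature $(2a-2,b-s)$. So the complements of two good embeddings are related by an isometry matching the two graphs. Together with the identity of $S$, it extends to $\Lambda$.

(ii). Goodness is an open condition on the compact space $\prod_{p\mid\det\Lambda}Gr(s,\Lambda\otimes\Q_p)$, and is automatic at the other primes. It holds for subspaces of the unimodular summand $U\oplus E_8(-1)$. Over $\Q_p$ this summand contains $U^3$. So by Witt's theorem every subspace of dimension $s\leq3$, degenerate or not, can be moved into it by $SO(\Lambda\otimes\Q_p)$. By weak approximation \cite[\S101]{OM63}, the $SO(\Lambda_\Q)$-translates of the good set cover the product. Take a finite subcover.
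\end{proof}

Choose a primitive negative definite sublattice $K'(-1)\subset\Lambda'$ of rank $b-10$, and put $K=E_8\oplus K'$. Write $\langle\,,\rangle$ for the positive form on $K$, and $|z|^2=\langle z,z\rangle/2$.

\begin{lemma}\label{sphere}
Let $0\neq\zeta\in K_\R$. For all large integers $r$ there is $z_r\in K$ with primitive $E_8$-component and $|z_r|^2=r$, such that $z_r/\sqrt r\to\zeta/|\zeta|$.
\end{lemma}

\begin{proof}
The lattice $E_8$ has $240\sum_{d\mid r}d^3$ vectors with $|z|^2=r$. For a homogeneous harmonic polynomial $P$ of degree $k>0$, the associated theta series is a cusp form of weight $4+k$. Hecke's bound then gives $\sum_{|z|^2=r}P(z/\sqrt r)=O(r^2)$; see \cite{Iwa97}.

By M\"obius inversion, the same bound holds for the sum over primitive vectors, and their number is at least a constant times $r^3$. Their directions therefore become equidistributed. For $K$, first choose the $K'$-component by rounding, and then the $E_8$-component. This proves the lemma when $\zeta$ has nonzero $E_8$-component, and the general case follows by approximation.
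\end{proof}

\subsection{Bounding the cells}

Let $\mathcal S$ be the set of all translates $\gamma g_i\Sigma$ with $\gamma\in O(\Lambda)$. It is finite, since each $g_i\Gamma g_i^{-1}$ is commensurable with $O(U\oplus\Lambda)$. Each member is a weak fan with support $\mathcal N$, so Lemma \ref{top} applies to it.

Put $L_0=U\oplus K(-1)\subset\Lambda$, with $q(x,y,z)=xy-|z|^2$. Let $f_0=(0,1,0)$, and let $C_0$ be the component of $\{q>0\}$ on which $x>0$. In the half-space model of $C_0/\R_{>0}$, the point $(x,y,z)$ has \textbf{foot} $z/x\in K_\R$ and \textbf{height} $\sqrt q/x$, and $f_0$ is at infinity.

Let $\omega\subset C_0$ be the set of points which, for every $\Sigma'\in\mathcal S$, are interior to a $b$-dimensional $\tau\subset\bar C_0$ with $e\wedge\tau\in\Sigma'$. This is an open cone, and it is dense by Lemma \ref{top}. It is invariant under translating the foot by $K$, since these translations are induced by Eichler transvections in $O(\Lambda)$.

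\begin{lemma}\label{avoid}
Let $\rho$ be a good cell of a member of $\mathcal S$, with lattice $S$. No good embedding $S\to\Lambda$ with image in $L_0$ sends a point of $\rho^\circ$ into $\omega$.
\end{lemma}

\begin{proof}
By Lemma \ref{good}(i), such an embedding is induced by some $\gamma\in O(\Lambda)$. Then $e\wedge\gamma\rho$ and a $b$-dimensional $e\wedge\tau$ belong to the same member of $\mathcal S$ and share an interior point. The interiors of $\gamma\rho$ and $\tau$ both lie in $C_0$, so the two cones form nilpotent orbits with the same $F$. This contradicts the weak fan axiom.
\end{proof}

\begin{prop}\label{bounded}
The determinants are bounded for all cells of dimension one or two, and for all cells of dimension three whose vertices are isotropic, in all members of $\mathcal S$.
\end{prop}

\begin{proof}
The maps $\gamma g_i$ and their inverses change determinants by bounded factors. By Lemma \ref{good}(ii), it therefore suffices in each case to treat good cells. We assume that the determinant of a good cell $\rho$ tends to infinity, and contradict Lemma \ref{avoid}. In Cases 1--3 the vector $z$ comes from Lemma \ref{sphere}, and the embedding is good because the $E_8$-component of $z$ is primitive. Fix a point of $\omega$ with foot $\zeta_0\neq0$ and height $t_0$.

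\medskip\noindent\textbf{Case 1.} \emph{$\rho$ is a ray with vertex $v$, and $r=q(v)\to\infty$.} Put $x=\lfloor\sqrt r/t_0\rfloor$ and $y=\lfloor x(t_0^2+|\zeta_0|^2)\rfloor$. Choose $z$ with $|z|^2=xy-r=x^2|\zeta_0|^2+O(x)$ and $z/x\to\zeta_0$. The embedding $v\mapsto(x,y,z)$ eventually sends $v$ into $\omega$.

\medskip\noindent\textbf{Case 2.} \emph{$\rho$ has vertices $v,v'$ with $r=q(v)>0$.} By Case 1, we may take $r$ fixed and $q(v')$ bounded. Then $(v,v')\to\infty$, so the hyperbolic length of $\rho$ is infinite or tends to infinity. Choose a basis $v,u$ of $S$ such that $0\leq(v,u)<2r$ and $v'$ has positive $u$-coordinate. Then $q(u)\to-\infty$.

Put $v_0=(1,r,0)$. Fix a real $u_0=(x_0,y_0,z_0)$ orthogonal to $v_0$, with $z_0\neq0$ and $v_0+u_0\in\omega$. Set
\[\lambda=\sqrt{q(u)/q(u_0)},\qquad x=\lfloor\lambda x_0\rfloor,\qquad y=(v,u)-rx.\]
Choose $z$ with $|z|^2=xy-q(u)=\lambda^2|z_0|^2+O(\lambda)$ and $z/\lambda\to z_0$. Then $v\mapsto v_0$, $u\mapsto(x,y,z)$ is a good embedding, and the image of $v+u/\lambda$ tends to $v_0+u_0\in\omega$. The point $v+u/\lambda$ lies at bounded distance from $v$ in the direction of $v'$, so it eventually belongs to $\rho^\circ$.

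\medskip\noindent\textbf{Case 3.} \emph{$\rho$ has two isotropic vertices $f,f'$.} Choose a basis $f,u$ of $S$ with $m=(f,u)>0$. The determinant is $m^2$. Choose $y$ and $z$ with $|z|^2=my-q(u)=m^2|\zeta_0|^2+O(m)$ and $z/m\to\zeta_0$. The good embedding $f\mapsto f_0$, $u\mapsto(m,y,z)$ sends $\rho^\circ$ onto the vertical line over $z/m$, which eventually meets $\omega$.

Since $mu-q(u)f$ is isotropic, we also have $(f,f')\leq m^2$. So there is a constant $\mu$ such that $(f,f')\leq\mu^2$ for all cells of this kind, good or not.

\medskip\noindent\textbf{Case 4.} \emph{$\rho$ has dimension three and isotropic vertices.} Let $f$ be a vertex, with neighbours $f',f''$. Choose a basis $f,k,u$ of $S$ with $(f,k)=0$ and $m=(f,u)>0$, and put $r=-q(k)$. The determinant is $2rm^2$, and $m$ divides $(f,f')\leq\mu^2$. Hence $r\to\infty$.

There are a height $t_1>\mu$ and a nonempty open $K$-periodic set $\Omega\subset K_\R$ such that $\omega$ contains all points of height $t_1$ over $\Omega$. Choose $\zeta$ with $\R\zeta$ dense in $K_\R/K$. By compactness, every sufficiently long segment with direction sufficiently close to $\zeta$ meets $\Omega$. Let $z'=z_r$ be given by Lemma \ref{sphere} for this $\zeta$, and let $z''$ be its $E_8$-component.

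Choose $z\in E_8$, linearly independent of $z''$ modulo each prime $p\mid m$, such that
\[\langle z,z'\rangle\equiv-(k,u),\qquad|z|^2\equiv-q(u)\pmod m.\]
This is possible by the Chinese remainder theorem. Indeed, over $\Z_p$ the vector $z''$ lies in a unimodular summand of $E_8$ of rank at most two, whose complement contains $U$. Choose a vector in the summand with the required product, and add a primitive vector of $U$ to adjust the norm.

For suitable integers $y,y'$ we now have an isometric embedding
\[f\mapsto f_0,\qquad k\mapsto(0,y',z'),\qquad u\mapsto(m,y,z).\]
It is good: the products of these three vectors with $(1,0,0)$, with $f_0$ and with the vectors of $E_8$ generate $\Z^3$ modulo every prime.

The image of $\rho$ is a convex ideal polygon with one vertex at infinity, lying over a line of direction $z'$. Adjacent finite vertices $f_1,f_2$ have feet at squared distance
\[\frac{(f_1,f_2)}{(f,f_1)(f,f_2)}\leq\mu^2.\]
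So the lower sides of the polygon have height at most $\mu/2$. The feet of $f'$ and $f''$ differ by a nonzero integer multiple of $z'/\big((f,f')(f,f'')\big)$, so they are at least $\sqrt r/\mu^4$ apart. The interior of the polygon contains the points of height $t_1$ over the open segment between them. It therefore eventually meets $\omega$.
\end{proof}

\subsection{The contradiction}

For any $L$, take $\tau$ as in Lemma \ref{top}. We show that $|\det L|$ is bounded independently of $L$.

Suppose $\tau$ has a vertex $v$ with $q(v)>0$. By Proposition \ref{bounded}, $q(v)$ is bounded, and the lattice of each two-dimensional face through $v$ contains a nonzero vector of $v^\perp$ of bounded norm. These vectors span the definite space $v^\perp\cap L_\R$. Hadamard's inequality bounds $|\det L|$.

Otherwise let $f,f'$ be adjacent vertices, so that $(f,f')\leq\mu^2$. The vectors $k$ attached in Case 4 to the three-dimensional faces through $f$ have bounded norm. They are the edge directions of the vertex figure at $f$, so they span the definite space $(f^\perp\cap L_\R)/\R f$. For a basis $k_1,\dots,k_{b-2}$ among them,
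\[|\det L|\leq(f,f')^2\,\big|\det\big((k_i,k_j)\big)\big|,\]
which is again bounded.

On the other hand, let $t_1,\dots,t_{2a-2}$ be a basis of a primitive positive definite sublattice of $\Lambda'$. Replacing $t_1$ by $t_1+(1,j,0)$, with $j>0$, gives primitive positive definite sublattices $T_j\subset\Lambda$ with $\det T_j\to\infty$. The lattices $L=T_j^\perp$ have signature $(1,b-1)$ and satisfy $|\det L|\geq\det T_j/|\det\Lambda|$. This contradiction proves \textbf{Theorem \ref{support}}. \qed

\section{Appendix: Two examples}

\subsection{The Hosono-Takagi cone}

Use the basis and the matrices $N_x,N_y$ of \cite[\S5]{Den21}, and let $\sigma=\langle N_x,N_y\rangle$. Consider $sN_x+tN_y$. Its only nonzero entries in columns $2,3$ are $(-s,-t)$, in row $1$. Its only nonzero entries in rows $4,5$ are $(t,s)^T$, in column $6$. For positive integers $s,t$, let $M\in\mathfrak{sp}(6,\Z)$ have the block
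\[\begin{pmatrix}st&-t^2\\-s^2&st\end{pmatrix}\]
in rows $2,3$ and columns $4,5$, and zeros elsewhere. Then $M^2=0$, $[M,sN_x+tN_y]=0$, and
\[Ad(1+kM)N_x=N_x+k[M,N_x].\]
The first row of $[M,N_x]$ is $(0,0,0,st,-t^2,0)$, so $[M,N_x]\notin\sigma_\R$.

Any finite-index subgroup contains $\gamma=1+kM$ for some $k\neq0$, and $\sigma\cap Ad(\gamma)\sigma$ is exactly the ray through $sN_x+tN_y$. Thus every rational interior ray of $\sigma$ is such an intersection. These $\gamma$ have trivial Levi factor, so the computation on $Gr_{-2}\g$ in \cite[\S6.2.1]{Den21} does not detect them.

\subsection{Dependence on the polarization}

Take Hodge numbers $(1,2,1,2,1)$. The forms
\[-Q=U^2\oplus\langle1,1,-1\rangle\qquad\text{and}\qquad-Q=U^2\oplus\langle1,1,-3\rangle\]
define isomorphic complex manifolds $D$. The first has Witt index $3$. The second has Witt index $2$, since $x^2+y^2=3z^2$ has no nonzero rational solution. By Theorem \ref{nogaps}, the second has a complete fan and the first has none.

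\end{document}
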